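\documentclass[12pt,a4paper]{article}
\usepackage[UKenglish]{babel}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{Shortest Paths in Weighted Unit Disk Graphs\\ in Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the unit disk graph of $n$ given points in the plane, with each edge weighted by its Euclidean length. We give a deterministic algorithm that finds a shortest path tree from a given source in $\OO(n\log n)$ time and $\OO(n)$ space. This matches the $\Omega(n\log n)$ lower bound; the fastest algorithm known before takes $\OO(n\log^2 n/\log\log n)$ time. As a by-product, we obtain a linear-size data structure for planar nearest neighbours with $\OO(\log n)$ query time and $\OO(\log n)$ amortized insertion time.
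\end{abstract}

\section{Introduction}

A set $P$ of $n$ points in the plane determines the \emph{unit disk graph} $G(P)$, in which $p,p'\in P$ are adjacent if their Euclidean distance $\|p-p'\|$ is at most $1$. We study the \emph{weighted} graph, where the edge $pp'$ has length $\|p-p'\|$. Given $P$ and a source $s\in P$, we want a shortest path tree from $s$. The graph may have quadratically many edges, so a fast algorithm cannot afford to list them. As usual for this problem, we work in the real RAM with square roots.

Roditty and Segal~\cite{rs} solved the problem in $\OO(n^{4/3+\varepsilon})$ time. Cabello and Jej\v{c}i\v{c}~\cite{cj} obtained $\OO(n^{1+\varepsilon})$ by running Dijkstra's algorithm on top of a dynamic structure for bichromatic closest pairs. They also gave an $\OO(n\log n)$-time algorithm for the unweighted graph, and noted that even testing whether $G(P)$ is connected needs $\Omega(n\log n)$ time in the algebraic decision tree model. The dynamic structures of Kaplan et al.~\cite{kmrss} and Liu~\cite{liu} reduced the overhead of their weighted algorithm to a polylogarithmic factor in expectation.

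Wang and Xue~\cite{wx} reached $\OO(n\log^2 n)$ by settling all the points of a grid cell at once. Their bottleneck is a sequence of insertions and nearest neighbour queries for additively weighted points. Brewer and Wang~\cite{bw} sped up this step and obtained $\OO(n\log^2 n/\log\log n)$ time, which has remained the best bound; see the account in~\cite{bw-implicit}. They also showed that $\OO(n\log n)$ comparisons suffice if all other work is free.

We close the gap: a shortest path tree can be computed deterministically in $\OO(n\log n)$ time and $\OO(n)$ space, for every input (Theorem~\ref{thm:main}). We keep the outer algorithm of Wang and Xue, with a finer grid, and remove its bottleneck in two steps.

The first step is a form of fractional cascading~\cite{cg} for convex polytopes in $\RR^3$. The logarithmic method of Bentley and Saxe~\cite{bs} splits the inserted points into $\OO(\log n)$ blocks, and we can spend only constant time per block in a query. Instead of locating the query in each block, we pass from one block to the next four polytope vertices whose convex hull contains the current point. Such \emph{witnesses} come from Chan's simplification~\cite{chan} of Chazelle's algorithm~\cite{chazelle} for intersecting two polytopes, which rests on the hierarchy of Dobkin and Kirkpatrick~\cite{dk}.

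The second step makes polytopes applicable. Additively weighted points in the plane lift naturally to $\RR^4$, but weighted points \emph{on a line} lift to $\RR^3$. We therefore replace each block by linearly many weighted points on a line that separates it from the queries. This changes the distances. However, we choose the new points so that the error at each vertex of the polytope is accounted for by at most two original points, and then a witness is enough to recover the exact answer.

The closest precedent for the first step is the work of Iacono and Nekrich~\cite{in}. For unweighted points they support nearest neighbour queries in $\OO(\log n)$ time and insertions in $\OO(\log^{1+\varepsilon}n)$ amortized time. They copy samples of large blocks into small ones, and ask of each block only its nearest point or a certificate that the block is irrelevant. We follow this plan, with different samples and certificates, and in passing lower their insertion time to $\OO(\log n)$ (Corollary~\ref{cor:nn}). Convexity was also used to speed up iterated search by Afshani, Nekrich and Staals~\cite{ans}.

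\paragraph{Organization} Section~\ref{sec:polytopes} deals with polytopes, Section~\ref{sec:nn} with weighted nearest neighbours, and Section~\ref{sec:sssp} with shortest paths. Two open questions close the paper.

\section{Searching in a sequence of polytopes}
\label{sec:polytopes}

Fix a box $\Gamma\subset\RR^3$ and a point $o$ in its interior. All halfspaces in this section are closed and have $o$ in their interior. A point \emph{violates} a halfspace if it lies outside it. A \emph{polytope} $K$ is the intersection of $\Gamma$ with finitely many halfspaces, stored as a doubly connected edge list. A facet is \emph{proper} if it is not contained in $\partial\Gamma$. We write $H(K)$ for the set of halfspaces of the proper facets and put $|K|=|H(K)|$. Thus $K=\Gamma\cap\bigcap H(K)$ has complexity $\OO(|K|+1)$. We do not assume general position.

A \emph{witness} for a point $z$ in $K$ is a set of at most four vertices of $K$, given by pointers, whose convex hull contains $z$. We often use the following consequence of Carath\'eodory's theorem: if $z$ is in the convex hull of $\OO(1)$ points with known witnesses in $K$, then some subset of the union of these witnesses is a witness for $z$, and we find it in $\OO(1)$ time by brute force. We call this \emph{combining} witnesses.

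\subsection{Witnesses}

The next two lemmas are essentially from~\cite{dk,chan}. We prove them in the form that we need.

\begin{lemma}\label{le:coarsen}
Let $|K|\ge 12$. In $\OO(|K|)$ time we can find a set $J\subseteq H(K)$ with $|J|\ge |K|/48$ and build the polytope $K'=\Gamma\cap\bigcap(H(K)\setminus J)$, so that the following hold.
\begin{enumerate}
\item[(a)] Each point of $K'$ violates at most one halfspace of $J$.
\item[(b)] Given $h\in J$ and $z\in K\cap\partial h$, we can find a witness for $z$ in $K$ in $\OO(1)$ time.
\item[(c)] Given $z$ and a witness for $z$ in $K'$, we can find in $\OO(1)$ time either the halfspace of $J$ that $z$ violates or a witness for $z$ in $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call two facets of $K$ adjacent if they share an edge. This gives a planar graph with at most $|K|+6$ nodes, fewer than half of which have degree $12$ or more. Hence at least $|K|/2-3\ge |K|/4$ proper facets have at most $11$ edges. Greedily pick at least a twelfth of them, pairwise non-adjacent, and let $J$ be their halfspaces. Then (b) is clear, because the facet $K\cap\partial h$ has at most $11$ vertices.

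The facets whose halfspaces are violated by a given point induce a connected subgraph. (Under polarity, this says that the vertices of a polytope in an open halfspace induce a connected subgraph.) A point of $K'$ can violate only halfspaces of $J$, and no two of these are adjacent. This proves (a).

The same connectivity shows that, for $h\in J$, the cap $K'\setminus h$ consists of the points of $\Gamma$ that violate $h$ but none of the at most $11$ halfspaces adjacent to $h$. So each cap is computed in $\OO(1)$ time. We obtain $K'$ in linear time by attaching the caps to $K$ and merging coplanar faces and collinear edges. A vertex of $K'$ that lies in a cap records the halfspace that it violates. Any other vertex of $K'$ is a vertex of $K$ and gets a pointer to it.

For (c), let $W$ be the given witness and let $J_W$ be the at most four halfspaces of $J$ violated by points of $W$. All other halfspaces of $J$ contain $\conv(W)$, so we test $z$ only against $J_W$. If it violates none, then $z$ lies in $T=\conv(W)\cap\bigcap J_W\subseteq K$. A vertex of $T$ either belongs to $W\cap K$ or lies in the facet $K\cap\partial h$ of some $h\in J_W$. Thus $z$ is in the convex hull of $\OO(1)$ known vertices of $K$, and we select a witness among them.
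\end{proof}

We call the passage from $K$ to $K'$ a \emph{coarsening step}.

\begin{lemma}\label{le:intersect}
Given polytopes $K_1$ and $K_2$, in $\OO(|K_1|+|K_2|+1)$ time we can compute $K_1\cap K_2$ and, for each of its vertices, a witness in $K_1$ and a witness in $K_2$.
\end{lemma}

\begin{proof}
Assume $|K_1|\ge |K_2|$. If $|K_1|<12$ we use brute force. Otherwise we apply Lemma~\ref{le:coarsen} to $K_1$, obtaining $J$ and $K_1'$, and recursively compute $R=K_1'\cap K_2$ with its witnesses. We have $K_1\cap K_2=R\cap\bigcap J$.

By Lemma~\ref{le:coarsen}(c) we learn, for each vertex of $R$, which halfspace of $J$ it violates, if any. For each $h\in J$ violated by some vertex we cut off $R\setminus h$, in time proportional to the total degree of the vertices that violate $h$. The new facet $R\cap\partial h$ is in the closure of $R\setminus h$, so by Lemma~\ref{le:coarsen}(a) it is contained in all halfspaces of $J$. Hence no cut removes anything created by another one, the cuts take linear time in total, and each vertex $v$ of $K_1\cap K_2$ lies on an edge of $R$.

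Combining the witnesses of the endpoints of that edge gives witnesses for $v$ in $K_2$ and in $K_1'$. Lemma~\ref{le:coarsen}(c) turns the latter into a witness in $K_1$. The recursive call reduces $|K_1|+|K_2|$ to at most $95/96$ of its value, so the total time is linear.
\end{proof}

\subsection{The cascade}

Fix a constant $r$ with $(47/48)^r\le 1/4$. Let $K^\downarrow$ be obtained from $K$ by $r$ coarsening steps, stopping early if fewer than $12$ proper facets remain. Then $|K^\downarrow|\le |K|/4+12$.

Let $K_0,\dots,K_L$ be polytopes with $|K_j|\le c\,2^j$ for a constant $c$. Define
\[
  Q_{L+1}=\Gamma,\qquad Q_j=K_j\cap Q_{j+1}^\downarrow\quad (j=L,\dots,0).
\]
\emph{Level $j$ of the cascade} stores the coarsening steps from $Q_{j+1}$ to $Q_{j+1}^\downarrow$, the polytope $Q_j$, and for each vertex of $Q_j$ a witness in $K_j$ and a witness in $Q_{j+1}^\downarrow$.

Let $\mathcal H=\bigcup_j H(K_j)$. This set contains $H(K)$ for every polytope $K$ stored in the cascade. A continuous curve $\gamma\colon[t^-,t^+]\to\Gamma$ is \emph{monotone} if, for every $h\in\mathcal H$, the set $\{t\mid\gamma(t)\in h\}$ is an interval $[t^-,t_h]$. We assume that $\gamma(t)$ and $t_h$ can be computed in constant time. The \emph{exit time} of $\gamma$ is
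\[
  t^\ast=\min\bigl(\{t^+\}\cup\{t_h\mid h\in\mathcal H\}\bigr).
\]
The procedure in Figure~\ref{fig:search} visits the levels from small to large and moves back along $\gamma$ whenever it discovers a violated halfspace.

\begin{figure}[htb]
\centering
\fbox{\begin{minipage}{.92\textwidth}
\begin{tabbing}
00\quad\=\quad\=\quad\=\quad\=\kill
\textsc{Search}$(\gamma)$\\
1\> $t\gets$ the largest value with $\gamma(t)\in Q_0$\\
2\> $W\gets$ a witness for $\gamma(t)$ in $Q_0$\\
3\> \textbf{for} $j=0,\dots,L$\\
4\>\> $t_j\gets t$; \ $W_j\gets$ a witness for $\gamma(t)$ in $K_j$\\
5\>\> $W\gets$ a witness for $\gamma(t)$ in $Q_{j+1}^\downarrow$\\
6\>\> \textbf{for} each coarsening step $K\to K'$ of level $j$, last to first\\
7\>\>\> \textbf{if} $\gamma(t)$ violates a halfspace $h$ removed in this step\\
8\>\>\>\> $t\gets t_h$\\
9\>\>\> $W\gets$ a witness for $\gamma(t)$ in $K$\\
10\> \textbf{return} $t$ and $(t_0,W_0),\dots,(t_L,W_L)$
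\end{tabbing}
\end{minipage}}
\caption{Searching the cascade along a monotone curve.}
\label{fig:search}
\end{figure}

\begin{thm}\label{thm:cascade}
The cascade has size $\OO(2^L)$. If $K_0,\dots,K_j$ are replaced by other polytopes obeying the size bound, it can be updated in $\OO(2^j)$ time. For a monotone curve $\gamma$ we can find in $\OO(L+1)$ time
\begin{itemize}
\item the exit time $t^\ast$ and, if $t^\ast<t^+$, a halfspace $h\in\mathcal H$ with $t_h=t^\ast$;
\item for each $j$, a value $t_j\ge t^\ast$ and a witness $W_j$ for $\gamma(t_j)$ in $K_j$.
\end{itemize}
\end{thm}

\begin{proof}
From $|Q_j|\le c\,2^j+|Q_{j+1}|/4+12$ we get $|Q_j|\le(2c+24)2^j$ by downward induction. By Lemmas~\ref{le:coarsen} and~\ref{le:intersect}, level $j$ is built from $K_j$ and $Q_{j+1}$ in $\OO(2^j)$ time and space. The levels above $j$ do not depend on $K_0,\dots,K_j$. This proves the first two claims.

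Consider \textsc{Search}$(\gamma)$. Lines 1 and 2 take constant time because $|Q_0|=\OO(1)$. We show that iteration $j$ starts with a witness $W$ for $\gamma(t)$ in $Q_j$ and takes constant time. In lines 4 and 5 we combine the witnesses stored at the vertices of $W$. Now suppose that we reach line 7 with a witness for $\gamma(t)$ in $K'$. Lemma~\ref{le:coarsen}(c) gives either the witness needed in line 9 or a violated halfspace $h$. In the second case $t_h<t$, and $\gamma(t_h)\in\partial h$ by continuity. By Lemma~\ref{le:coarsen}(a), the point $\gamma(t)$ lies in every halfspace of $H(K)\setminus\{h\}$, and by monotonicity so does $\gamma(t_h)$. Thus $\gamma(t_h)\in K\cap\partial h$, and Lemma~\ref{le:coarsen}(b) gives the witness for line 9. After at most $r$ rounds of the inner loop we have a witness in $Q_{j+1}$.

At all times $t$ equals $t^+$ or $t_h$ for a known $h\in\mathcal H$, so $t\ge t^\ast$. Since $\gamma(t_j)\in K_j$, we have $t_j\le t_h$ for all $h\in H(K_j)$. As $t$ never increases, its final value is $t^\ast$.
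\end{proof}

The following consequence is not needed for shortest paths, but it shows how the cascade is used.

\begin{cor}\label{cor:nn}
A set of $n$ points in the plane can be maintained under insertions in $\OO(n)$ space and $\OO(\log n)$ amortized time per insertion, so that a Euclidean nearest neighbour of a query point is found in $\OO(\log n)$ worst-case time.
\end{cor}

\begin{proof}
Take $\Gamma=[-M,M]^2\times[-M^2,M^2]$ and $o=(0,0,-1)$, where $M$ is a symbolic, arbitrarily large number. Every test is then the sign of a polynomial of constant degree in $M$, which we read from its leading coefficient. Map a point $p$ to the halfspace $\{(q,\zeta)\mid \zeta\le\|p\|^2-2\langle p,q\rangle\}$. For a query $q$, the curve $\gamma(t)=(q,t)$ is monotone, and the halfspace of $p$ has $t_h=\|p-q\|^2-\|q\|^2$. So the exit time identifies a nearest neighbour.

Keep the points in blocks $S_0,\dots,S_L$, where $L=\lfloor\log_2 n\rfloor$ and $|S_j|\in\{0,2^j\}$. Let $K_j$ be the intersection of $\Gamma$ with the halfspaces of $S_j$. An insertion finds the first empty block $S_j$, increasing $L$ if necessary, and moves the new point and $S_0,\dots,S_{j-1}$ into it. We compute the new $K_j$ by successive applications of Lemma~\ref{le:intersect} and update the cascade, in $\OO(2^j)$ time overall. For each $j$ this happens at most $n/2^j$ times.
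\end{proof}

\section{Weighted nearest neighbours}
\label{sec:nn}

In this section a \emph{site} is a point $a\in(-1,1)\times(-2,0)$ with a weight $w_a\in[0,2)$, and \emph{query points} lie in $[-1,1]\times[8,14]$. For a site $a$ and a nonempty set $S$ of sites we put
\[
  f_a(q)=w_a+\|q-a\|,\qquad f_S(q)=\min_{a\in S}f_a(q).
\]
A site attaining the minimum is \emph{nearest} to $q$. The triangle inequality gives
\begin{equation}\label{eq:lip}
  f_S(q)\le f_S(x)+\|q-x\|\qquad\text{for all }q,x\in\RR^2.
\end{equation}
We write $q=(q_1,q_2)$. Let $\Sigma=[-1,1]\times[0,20]$ and let $I$ be its bottom side. A segment from a point of $\Sigma$ to a site leaves $\Sigma$ through $I$, and on $I$ we have $0<f_a<2+\sqrt8<5$.

\subsection{Voronoi diagrams and tiles}

Let $V^+(S)$ be the part above the horizontal axis of the additively weighted Voronoi diagram of $S$, that is, of the subdivision of the plane by nearest site. It has complexity $\OO(|S|)$ and its edges are pieces of hyperbolas or lines~\cite{fortune}.

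\begin{thm}[Brewer and Wang {\cite[Theorem~2 of the arXiv version]{bw}}]\label{thm:merge}
Let $S$ and $S'$ be sets of at most $m$ weighted points, all below the horizontal axis. From $V^+(S)$ and $V^+(S')$ one can compute $V^+(S\cup S')$ in $\OO(m)$ time.\qed
\end{thm}

We may assume that the weights are generic in the following sense: $|w_a-w_b|\ne\|a-b\|$ for distinct sites; no point is at the same weighted distance from four sites, no point of $\partial\Sigma$ or of the axis from three, and no corner of $\Sigma$ from two; and bisectors meet the axis and the sides of $\Sigma$ transversally. Each condition fails only for a lower-dimensional semialgebraic set of weights. Hence all of them hold once we add a symbolic infinitesimal $\epsilon_i$ to the $i$th weight, where $1\gg\epsilon_1\gg\epsilon_2\gg\dots>0$; see~\cite{em}. Every object handled in this section, including every vertex of a polytope, is determined by $\OO(1)$ sites and possibly the query point. So each test reduces to signs of fixed polynomials in $\OO(1)$ input numbers, and still takes constant time. A site that is nearest for the perturbed weights is nearest for the original ones.

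Voronoi regions are star-shaped in a strict sense: if $a$ is nearest to $q$, then $a$ is the \emph{only} nearest site of each point $y$ in the open segment $qa$. Indeed, if $f_b(y)\le f_a(y)$ for some $b\neq a$, then
\[
  f_a(q)\le f_b(q)\le f_b(y)+\|q-y\|\le f_a(y)+\|q-y\|=f_a(q).
\]
Equality throughout puts $b$ on the ray from $q$ through $a$ and gives $|w_a-w_b|=\|a-b\|$, which we have excluded.

Let $V(S)$ be $V^+(S)$ clipped to $\Sigma$. Its vertices include the corners of $\Sigma$ and the points where Voronoi edges meet $\partial\Sigma$, and its edges include the pieces of $\partial\Sigma$ between these points. Clipping takes linear time, since by star-shapedness the crossings of the boundary of a face with a side of $\Sigma$ come in the same order along both.

For each vertex $v$ of $V(S)$ and each site $a$ nearest to $v$, the segment $va\cap\Sigma$ is a \emph{spoke}, as in~\cite{kirkpatrick,bw}. Its endpoint $x$ on $I$ is its \emph{foot}, and $a$ is an \emph{owner} of $x$. If $v\in I$, the spoke is a single point. Each point $y$ of the spoke satisfies
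\begin{equation}\label{eq:spoke}
  f_S(y)=f_S(x)+\|y-x\|.
\end{equation}
Let $X$ be the set of all feet. We have $|X|=\OO(|S|)$.

Consider an edge $e$ of $V(S)$ that is not part of $I$. Its interior points have the same two nearest sites if $e$ is a Voronoi edge, and the same single nearest site if $e\subset\partial\Sigma$. The \emph{tile} $\sigma$ of $e$ is the union of the segments $qa\cap\Sigma$, where $q$ ranges over the closed edge $e$ and $a$ over these one or two sites. We call them the \emph{sites of $\sigma$}; each point of $\sigma$ has a nearest site among them. The segments at the two endpoints of $e$ are the at most four spokes of $\sigma$. Let $X_\sigma$ be their feet.

The tiles cover $\Sigma$: from any point of $\Sigma$, walk directly away from a nearest site until the first edge that is not part of $I$. By strict star-shapedness, a point of $\sigma$ that is not on a spoke of $\sigma$ lies in no other tile and on no other spoke. Since tiles are closed, the boundary of $\sigma$ relative to $\Sigma$ is contained in the spokes of $\sigma$. It also follows that $X\cap\sigma=X_\sigma$.

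\begin{lemma}\label{le:tile}
Let $\sigma$ be a tile, $q\in\sigma$ and $x\in I\setminus\sigma$. There is a foot $x'\in X_\sigma$ with
\[
  f_S(x')+\|q-x'\|\le f_S(x)+\|q-x\|.
\]
\end{lemma}

\begin{proof}
The segment $xq$ lies in $\Sigma$ and enters $\sigma$, so it contains a point $y$ of a spoke of $\sigma$. Let $x'$ be the foot of that spoke. By~\eqref{eq:spoke} and~\eqref{eq:lip},
\begin{align*}
  f_S(x')+\|q-x'\| &\le f_S(x')+\|y-x'\|+\|q-y\| = f_S(y)+\|q-y\|\\
  &\le f_S(x)+\|y-x\|+\|q-y\| = f_S(x)+\|q-x\|.\qedhere
\end{align*}
\end{proof}

\subsection{Lifting to three dimensions}

For a point $x=(x_1,0)\in I$ and a weight $\omega\in(0,5)$, define the halfspace
\[
  h(x,\omega)=\{(\xi,t,\zeta)\mid \zeta\le 2\omega t-\omega^2-2x_1\xi+x_1^2\}.
\]
For $q\in\RR^2$ and $t\in\RR$, define $\Lambda(q,t)=(q_1,\,t,\,t^2-\|q\|^2)$. Expanding the squares shows that $\Lambda(q,t)\in h(x,\omega)$ if and only if $(t-\omega)^2\le\|q-x\|^2$. Hence, for $t\ge7$,
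\begin{equation}\label{eq:lift}
  \Lambda(q,t)\in h(x,\omega)\iff t\le\omega+\|q-x\|,
\end{equation}
and $\Lambda(q,t)$ is on the bounding plane exactly when equality holds.

We use Section~\ref{sec:polytopes} with
\[
  U=[-1,1]\times[7,20],\qquad \Gamma=U\times[-400,400],\qquad o=(0,10,-100).
\]
Over $U$, the plane bounding $h(x,\omega)$ has height between $-1$ and $203$. So $h(x,\omega)$ contains $o$ and the bottom of $\Gamma$ in its interior, and it misses the top of $\Gamma$. We associate with $S$ the polytope
\[
  K(S)=\Gamma\cap\bigcap_{x\in X}h(x,f_S(x)),
\]
and we set $K(\emptyset)=\Gamma$. Each halfspace records an owner of its foot. Only finitely many points of $I$ contribute to $K(S)$; the next lemma accounts for all the others.

\begin{lemma}\label{le:block}
From $V^+(S)$ we can compute in $\OO(|S|)$ time the polytope $K(S)$ and, for each of its vertices $v$, a set $N(v)\subseteq S$ of at most two sites with the following property. For every $x\in I$, if $v$ violates $h(x,f_S(x))$, then $N(v)$ contains a site of $S$ nearest to $x$.
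\end{lemma}

\begin{proof}
The polytope $K(S)$ is the part of $\Gamma$ on or below the graph of $E\colon U\to\RR$, the lower envelope of the planes of the feet. For $q\in\Sigma$ let
\[
  g(q)=\min_{x\in X}\bigl(f_S(x)+\|q-x\|\bigr),\qquad \Phi(q)=(q_1,g(q)).
\]
The function $g$ is continuous and strictly increasing in $q_2$. It is smaller than $7$ on $I$ and larger than $20$ on the top side of $\Sigma$. Thus $\Phi$ is a homeomorphism from $\Sigma$ onto a region that contains $U$.

Suppose that $\Phi(q)\in U$. By~\eqref{eq:lift}, the point $\Lambda(q,g(q))$ lies in the halfspaces of all feet, and on the planes of exactly those feet that attain $g(q)$. So it is the point of the graph of $E$ over $\Phi(q)$. If $q$ lies in a tile $\sigma$, then Lemma~\ref{le:tile} and $X\cap\sigma=X_\sigma$ show that $g(q)$ is attained by a foot of $X_\sigma$. Therefore, over $\Phi(\sigma)\cap U$, the function $E$ is the lower envelope of the at most four planes of $X_\sigma$.

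By~\eqref{eq:lip} and~\eqref{eq:spoke}, on each spoke $g$ equals $f_S$ and is affine, so $\Phi$ maps spokes to segments. It maps the vertical sides of $\Sigma$ into the lines $\xi=\pm1$, and the horizontal sides to curves disjoint from $U$. Hence the sets $\Phi(\sigma)\cap U$ subdivide $U$ into polygonal pieces of constant complexity, which meet along the images of the spokes shared by their tiles. We compute each piece, and $E$ over it, in constant time. We then glue the results along the spokes and merge coplanar faces and collinear edges. This yields the graph of $E$, and so $K(S)$, in $\OO(|S|)$ time.

The four bottom corners of $\Gamma$ violate no halfspace $h(x,\omega)$, and for them we set $N(v)=\emptyset$. Any other vertex $v$ is on the graph of $E$ and was produced over the piece of some tile $\sigma$. We let $N(v)$ be the sites of $\sigma$. We have $v=\Lambda(q,g(q))$ for some $q\in\sigma$. If $v$ violates $h(x,f_S(x))$, then $f_S(x)+\|q-x\|<g(q)$ by~\eqref{eq:lift}. Lemma~\ref{le:tile} now forces $x\in\sigma$, and so a site of $\sigma$ is nearest to $x$.
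\end{proof}

\begin{thm}\label{thm:wnn}
A set of $m$ sites in $(-1,1)\times(-2,0)$ with weights in $[0,2)$ can be maintained under insertions in $\OO(m)$ space and $\OO(\log m)$ amortized time per insertion, so that a site nearest to a query point $q\in[-1,1]\times[8,14]$ is found in $\OO(\log m)$ worst-case time.
\end{thm}

\begin{proof}
Keep the current set $S$ in blocks $S_0,\dots,S_L$, where $L=\lfloor\log_2m\rfloor$ and $|S_j|\in\{0,2^j\}$. For each block store $V^+(S_j)$ and $K_j=K(S_j)$ with its sets $N(\cdot)$, and maintain the cascade of $K_0,\dots,K_L$. This takes $\OO(m)$ space. An insertion finds the first empty block $S_j$ and moves the new site and $S_0,\dots,S_{j-1}$ into it. We merge their diagrams in this order with Theorem~\ref{thm:merge}, apply Lemma~\ref{le:block}, and update the cascade with Theorem~\ref{thm:cascade}. This takes $\OO(2^j)$ time and happens at most $m/2^j$ times for each $j$.

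For a query $q$, let $\gamma(t)=\Lambda(q,t)$ for $7\le t\le20$. The third coordinate stays in $[-148,336]$, so $\gamma$ lies in $\Gamma$. By~\eqref{eq:lift} the curve is monotone: for $h=h(x,\omega)$ we have $t_h=\omega+\|q-x\|$, which lies between $8$ and $5+\sqrt{200}<20$. In particular $t^\ast<20$ when $S\neq\emptyset$. We apply Theorem~\ref{thm:cascade} and collect these \emph{candidates}:
\begin{itemize}
\item the owner $a^\ast$ recorded with the halfspace that attains $t^\ast$;
\item the sites in $N(v)$, for each nonempty block $S_j$ and each $v\in W_j$.
\end{itemize}
There are at most $8(L+1)+1$ candidates, and we return one that minimizes $f_a(q)$. The query takes $\OO(\log m)$ time.

It remains to show that some candidate attains $\mu=f_S(q)$. If $x^\ast$ is the foot of the halfspace attaining $t^\ast$, then
\[
  t^\ast=f_{a^\ast}(x^\ast)+\|q-x^\ast\|\ge f_{a^\ast}(q)\ge\mu.
\]
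So if $t^\ast=\mu$, the site $a^\ast$ is nearest. Suppose that $t^\ast>\mu$. Let $a$ be a site nearest to $q$, let $S_j$ be its block, and let $x$ be the point where the segment $qa$ meets $I$. Then $f_{S_j}(x)=f_a(x)$ and
\[
  f_{S_j}(x)+\|q-x\|=\mu<t^\ast\le t_j.
\]
By~\eqref{eq:lift}, the point $\gamma(t_j)$ violates $h(x,f_{S_j}(x))$. Since $\gamma(t_j)\in\conv(W_j)$, some vertex $v\in W_j$ violates this halfspace too. By Lemma~\ref{le:block} there is a site $b\in N(v)$ with $f_b(x)=f_{S_j}(x)$. This site is a candidate, and $f_b(q)\le f_b(x)+\|q-x\|=\mu$.
\end{proof}

\section{Weighted shortest paths}
\label{sec:sssp}

We now return to $G(P)$ and write $d(\cdot,\cdot)$ for distances in it. The algorithm and the arguments of this section are those of Wang and Xue~\cite{wx}, with two adjustments that let us apply Theorem~\ref{thm:wnn}: the grid is finer, and the edges inside a cell are relaxed before the edges that leave it. We include the proofs for completeness.

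\subsection{Algorithm}

Partition the plane into half-open square \emph{cells} of side $\delta=1/12$, and ignore the cells without points of $P$. Put $P_C=P\cap C$. Each point of a cell is at distance less than $\delta$ from its centre. Two cells, possibly equal, are \emph{neighbours} if their centres are at distance at most $1+2\delta$. Each cell has $\OO(1)$ neighbours, and every edge of $G(P)$ joins neighbouring cells.

We keep a tentative distance $\dist[p]$ and a parent $\pi[p]$ for each $p\in P$. The operation \textsc{Relax}$(C,C')$ finds, for each $b\in P_{C'}$, a point $a$ attaining
\begin{equation}\label{eq:relax}
  \min\{\dist[a]+\|a-b\|\mid a\in P_C,\ \|a-b\|\le1\},
\end{equation}
using the values of $\dist[\cdot]$ from before the call. If the minimum exists and is smaller than $\dist[b]$, it becomes the new $\dist[b]$, and $\pi[b]$ is set to $a$. The operation \textsc{Push}$(C,C')$ is \textsc{Relax}$(C,C)$ followed by \textsc{Relax}$(C,C')$. The \emph{key} of a cell $C$ is the minimum of $\dist[\cdot]$ over $P_C$. Figure~\ref{fig:sssp} gives the algorithm.

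\begin{figure}[htb]
\centering
\fbox{\begin{minipage}{.92\textwidth}
\begin{tabbing}
00\quad\=\quad\=\quad\=\kill
\textsc{ShortestPathTree}$(P,s)$\\
1\> $\dist[p]\gets\infty$ and $\pi[p]\gets$ \textsc{nil} for all $p\in P$; \ $\dist[s]\gets0$\\
2\> compute the cells and mark all of them unfinished\\
3\> \textbf{while} some unfinished cell has a finite key\\
4\>\> $C\gets$ an unfinished cell with smallest key\\
5\>\> \textbf{for} each neighbour $C'$ of $C$: \ \textsc{Push}$(C',C)$\\
6\>\> \textbf{for} each neighbour $C'$ of $C$: \ \textsc{Push}$(C,C')$\\
7\>\> mark $C$ finished\\
8\> \textbf{return} $\dist[\cdot]$ and $\pi[\cdot]$
\end{tabbing}
\end{minipage}}
\caption{Computing a shortest path tree one cell at a time.}
\label{fig:sssp}
\end{figure}

\subsection{Correctness and Complexity}

\begin{lemma}\label{le:correct}
When \textsc{ShortestPathTree}$(P,s)$ ends, $\dist[p]=d(s,p)$ for all $p\in P$, and $\pi[\cdot]$ is a shortest path tree of the component of $s$.
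\end{lemma}

\begin{proof}
Every finite value $\dist[p]$ is the length of a walk from $s$ to $p$, so $\dist[p]\ge d(s,p)$ throughout. We prove the following invariant: if $p$ is in a finished cell, then $\dist[p]=d(s,p)$, and $\dist[p']\le d(s,p)+\|p-p'\|$ for every edge $pp'$.

Suppose that line 4 selects $C$, with key $\kappa$. Every point $u$ with $d(s,u)<\kappa$ is in a finished cell. Otherwise, let $u'$ be the first point in an unfinished cell along a shortest path from $s$ to $u$. Either $u'=s$ or the invariant applies to its predecessor, so $\dist[u']=d(s,u')<\kappa$. This contradicts the choice of $C$.

Let $p\in P_C\setminus\{s\}$. Since $P_C$ is a clique, $d(s,p)\le\kappa+1$. Take a shortest path $s=p_0,\dots,p_k=p$ with the fewest edges. We claim that $\dist[p_{k-1}]=d(s,p_{k-1})$ before line 5. This is clear if $k=1$. If $k\ge2$, then $\|p_{k-2}-p\|>1$, as otherwise we could skip $p_{k-1}$. Hence $d(s,p_{k-2})<d(s,p)-1\le\kappa$. So $p_{k-2}$ is in a finished cell, and the invariant gives the claim. Consequently $\dist[p]=d(s,p)$ after line 5. Line 6 then relaxes all edges with an endpoint in $P_C$, so the invariant holds after line 7.

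At the end every point reachable from $s$ is in a finished cell, since otherwise the first point in an unfinished cell along a path from $s$ would give that cell a finite key. For a reachable $p\ne s$, the last update of $p$ shows that $d(s,p)\ge d(s,\pi[p])+\|p-\pi[p]\|$, and so equality holds. Edge lengths are positive, so the parents form a shortest path tree.
\end{proof}

\begin{lemma}\label{le:push}
For neighbouring cells $C$ and $C'$, the operation \textsc{Push}$(C,C')$ can be performed in $\OO(m\log m)$ time and $\OO(m)$ space, where $m=|P_C|+|P_{C'}|$.
\end{lemma}

\begin{proof}
If the key of $C$ is infinite there is nothing to do, so assume that it is finite. Let $D$ be the distance between the centres of $C$ and $C'$. If $D\le1-2\delta$, the condition $\|a-b\|\le1$ in~\eqref{eq:relax} always holds. We then perform \textsc{Relax}$(C,C')$ by building the additively weighted Voronoi diagram of the points of $P_C$ with finite $\dist[\cdot]$~\cite{fortune} and locating the points of $P_{C'}$ in it~\cite{egs}. In particular, this handles \textsc{Relax}$(C,C)$.

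It remains to perform \textsc{Relax}$(C,C')$ when $1-2\delta<D\le1+2\delta$. After \textsc{Relax}$(C,C)$, the values of $\dist[\cdot]$ on $P_C$ exceed the key $\kappa$ of $C$ by at most $\sqrt2\,\delta$. Scale the plane by $12$ and move it rigidly so that the centres of $C$ and $C'$ become $(0,-1)$ and $(0,12D-1)$. Give each $a\in P_C$ the weight $w_a=12(\dist[a]-\kappa)$. Now
\[
  P_C\subset(-1,1)\times(-2,0),\qquad w_a\in[0,\sqrt2],\qquad P_{C'}\subset(-1,1)\times(8,14),
\]
and two points are adjacent when their distance is at most $12$. For each $b\in P_{C'}$ we have to minimize $f_a(b)$ over the sites $a$ adjacent to $b$.

Sort $P_C$ as $a_1,\dots,a_k$ by nondecreasing weight. For $b\in P_{C'}$, let $i(b)$ be the smallest index $i$ such that $a_i$ is adjacent to $b$; we ignore $b$ if there is none. Put $i=i(b)$. All sites adjacent to $b$ are among $a_i,\dots,a_k$. If $j>i$ and $a_j$ is not adjacent to $b$, then
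\[
  f_{a_j}(b)>w_{a_j}+12\ge w_{a_i}+12\ge f_{a_i}(b).
\]
So any site nearest to $b$ in $\{a_i,\dots,a_k\}$ is adjacent to $b$ and attains~\eqref{eq:relax}. We insert $a_k,a_{k-1},\dots,a_1$ into the structure of Theorem~\ref{thm:wnn} and query each $b$ right after inserting $a_{i(b)}$. This takes $\OO(m\log m)$ time and $\OO(m)$ space.

We still have to find the indices $i(b)$. Let $u_i\colon[-1,1]\to\RR$ describe the upper arc of the circle of radius $12$ around $a_i$. Then $b=(b_1,b_2)$ is adjacent to $a_i$ exactly when $b_2\le u_i(b_1)$. The functions $u_i$ are translates of one strictly concave function, so any two cross at most once. Their upper envelopes thus have linear size and can be merged in linear time.

Sort $P_{C'}$ by first coordinate. Cut $a_1,\dots,a_k$ into $\OO(\log m)$ runs of at most $\lceil m/\log m\rceil$ consecutive sites, and treat the runs in order. For the current run, build a balanced binary tree over its sites and store at each node the upper envelope of its subtree. This takes $\OO(m)$ time and space. One scan along the envelope of the root finds the still unassigned points of $P_{C'}$ that are adjacent to a site of the run. Pass these points down the tree in sorted order, again by scanning, and send a point to the left child exactly when it is on or below the envelope of that child. Each such point $b$ ends at the leaf $a_{i(b)}$. A run costs $\OO(m)$ time plus $\OO(\log m)$ per assigned point, which gives $\OO(m\log m)$ in total.
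\end{proof}

\begin{thm}\label{thm:main}
Given a set $P$ of $n$ points in the plane and a source $s\in P$, the distances and a shortest path tree from $s$ in the weighted graph $G(P)$ can be computed deterministically in $\OO(n\log n)$ time and $\OO(n)$ space.
\end{thm}

\begin{proof}
We run \textsc{ShortestPathTree}$(P,s)$, which is correct by Lemma~\ref{le:correct}. Points farther than $n$ from $s$ are unreachable and can be discarded. With the grid anchored at $s$, the cell of each remaining point is found by binary search, so no floor function is needed. Sorting then gives the sets $P_C$ and the neighbours of each cell in $\OO(n\log n)$ time.

Each cell is selected at most once, so \textsc{Push} is called at most twice for each ordered pair of neighbours. Since each cell has $\OO(1)$ neighbours, the values $m$ in Lemma~\ref{le:push} add up to $\OO(n)$, and all calls together take $\OO(n\log n)$ time. We keep the unfinished cells in a binary heap and recompute the keys of the two cells involved after each call. This adds $\OO(n\log n)$ time. The working space of a call is released when it ends.
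\end{proof}

\section{Conclusions}

The distances from $s$ reveal whether $G(P)$ is connected. By the lower bound of Cabello and Jej\v{c}i\v{c}~\cite{cj}, the running time in Theorem~\ref{thm:main} is therefore optimal in the algebraic decision tree model, and the weighted and unweighted problems both have complexity $\Theta(n\log n)$. Two related questions remain.
\begin{itemize}
\item Does Theorem~\ref{thm:wnn} hold for arbitrary weighted sites and arbitrary query points? Our lifting to three dimensions depends on their separation.
\item Can weighted shortest paths be found in $\OO(n\log n)$ time for disks of different radii? The best bounds that we know of are $\OO(n\log^4n)$ deterministic time~\cite{aox} and $\OO(n\log^3n\log\log n)$ expected time~\cite{wang}.
\end{itemize}

\end{document}
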